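\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Yb}{\bar{Y}}
\newcommand{\Dcr}{D_{\mathrm{cris}}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
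\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Kim's conjecture for almost all $p$-adic curves]{Non-abelian Chabauty over finitely generated fields: Kim's conjecture for almost all $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a pointed curve of genus at least $2$ with big monodromy over a finitely generated field $K$ of characteristic $0$. We prove that, for almost every embedding of $K$ into a $p$-adic field, the Chabauty--Kim locus in large depth is exactly $X(K)$. No assumption is made on the Mordell--Weil rank, on Tate--Shafarevich groups, or on the reduction of $X$. In particular, almost every odd degree hyperelliptic curve over $\Zp$ satisfies Kim's conjecture over every subfield of $\Qp$ that is finite over its field of definition.
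\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The method of Chabauty \cite{Cha41} and Coleman \cite{Col85} places the rational points of a curve $X/\Q$ of genus $g$ inside a finite set of $p$-adic points, provided that the rank of the Jacobian is less than $g$. Balakrishnan, Besser and M\"uller \cite{BBM16} used $p$-adic heights to reach rank $g$, for integral points on hyperelliptic curves, and Balakrishnan and Dogra \cite{BD18} carried this over to rational points. These are the first two steps of Kim's method \cite{Kim05,Kim09}, which produces a chain
\[
X(\Qp)\supset X(\Qp)_1\supset X(\Qp)_2\supset\cdots\supset X(\Q).
\]
A point lies in $X(\Qp)_n$ if its torsor of $n$-step unipotent paths is the localization of a global Selmer class.

One wants to know two things about this chain. The first is that it becomes finite, whatever the rank. For the dimension inequality on which this depends, see \cite{CK10} and the recent work of Zehavi \cite{Zeh26}. The second is \emph{Kim's conjecture} \cite{BDCKW18}, which predicts that $X(\Qp)_n=X(\Q)$ for large $n$. It would make it unnecessary to remove extra $p$-adic points by a sieve, as in the last step of \cite{BBM16}. The conjecture and its variants for integral points have been verified in special cases; see, for instance, \cite{BDCKW18,Bia20,BKL,BBD26}.

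The definitions make sense for a curve over any finitely generated subfield $K$ of a $p$-adic field $F$, and we recall them in Section~\ref{sec:local}. Our purpose is to prove the conjecture in this setting for a general embedding. Write $K$ as the function field of a smooth variety $B$ over a number field $k$, over which $X$ spreads out to a smooth family. We say that $X$ has \emph{big monodromy} if the geometric monodromy of this family is Zariski dense in $\Sp_{2g}$. This property is unaffected by finite extensions of $K$. The embeddings of $K$ into $F$ that extend a given embedding of $k$ form a subset of full measure in the $p$-adic manifold $B(F)$.

\begin{theorem}\label{introthm}
Let $X$ be a smooth projective curve of genus $g\ge2$ with a base point over a finitely generated field $K$ of characteristic $0$, and suppose that $X$ has big monodromy. Let $p$ be any prime and $F$ any finite extension of $\Qp$. Then, for almost every embedding $K\to F$,
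\[
X(F)_n=X(K)\qquad\text{for all large }n.
\]
\end{theorem}

Theorem~\ref{mainthm} is more precise. On a compact set of parameters a single depth suffices, and the exceptions lie in a proper Zariski closed subset. Thus, in a family with one parameter, there are only finitely many exceptions in each compact set. For the curves considered in \cite{BBM16} we obtain the following.

\begin{corollary}\label{introcor}
Let $g\ge2$. For Haar-almost every monic $f\in\Zp[x]$ of degree $2g+1$, the curve $X:y^2=f(x)$ has the following property. If $K\subset\Qp$ is any finite extension of the field generated by the coefficients of $f$, then the loci attached to $X/K$ satisfy $X(\Qp)_n=X(K)$ for large $n$.
\end{corollary}

The ranks that occur in Theorem~\ref{introthm} are unbounded in every genus (see Section~\ref{sec:examples}). We know of no earlier work proving Kim's conjecture, at a $p$-adic place of a field of characteristic $0$, for curves with geometrically simple Jacobian of arbitrarily large rank.

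We stress that Kim's conjecture over number fields is not proved here. A curve with big monodromy is not defined over $\bar\Q$, and the variation of moduli is essential to the argument (see Remark~\ref{numberfields}). We also do not make the depth or the exceptional set explicit.

The proof runs as follows. A point of the Chabauty--Kim locus gives a cocycle from a geometric monodromy algebra to the Lie algebra of the fundamental group. This cocycle is fixed by Frobenius and respects the Hodge filtration. In depth $n$, the cocycles fixed by Frobenius form a variety of dimension $O(n^2g^n)$. If a cocycle is non-zero in depth three, then respecting the Hodge filtration imposes at least $\gamma^n$ conditions on the periods, for some $\gamma>g$. Functional transcendence now confines the locus to multisections on which the cocycle vanishes in depth three, and we show that these come from points of $X(K)$.

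Several of the ideas are borrowed. The use of $p$-adic period maps together with an Ax--Schanuel theorem is due to Lawrence and Venkatesh \cite{LV20}, and Betts and Stix \cite{BS25} applied such period maps to Galois sections. Dogra \cite{Dog} used the version of Ax--Schanuel in \cite{BCFN} to study Chabauty's method in families. Hain \cite{Hai11} used weights and the symplectic decomposition of the Lie algebra of a surface group to determine the rational points of generic curves, and Section~\ref{sec:codim} owes its starting point to that work. The last step rests on a theorem of Betts and Dogra \cite{BeDo}.

We end with two families of hyperelliptic curves to which the theorem applies.

\section{Selmer classes as Hodge cocycles}\label{sec:local}

In this section we prove Theorem~\ref{cocyclethm}, which replaces membership in the Chabauty--Kim locus by an algebraic condition on periods.

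Let $B$ be a smooth geometrically connected variety over a number field $k$, and put $K=k(B)$. Let $\pi:\XX\to B$ be a smooth projective family of geometrically connected curves of genus $g\ge2$, with a section $x_0$ and generic fiber $X$. Put $V=(R^1\pi_*\Qp)^\vee$. We assume throughout that the image of $\pi_1(B_{\bar k})$ is Zariski dense in $\Sp(V)$.

Let $U_n$ be the $n$-step $\Qp$-unipotent \'etale fundamental group of the fibers of $\pi$, based at $x_0$. It is a local system of groups on $B$. The paths from $x_0$ to a variable point of the fiber form a $U_n$-torsor $P$ on $\XX$. Put
\[
\Sel_n=H^1(\pi_1(B),U_n(\Qp)),
\]
and write $P_a$ for the torsor on $B$ corresponding to $a\in\Sel_n$. Fix a finite extension $F$ of $\Qp$ and an embedding $k\subset F$. For $b\in B(F)$ define
\[
\XX_b(F)_n=\{y\in\XX_b(F):\ P_y\cong P_{a,b}\text{ as }G_F\text{-equivariant torsors, for some }a\in\Sel_n\},
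\]
and let $\Sigma_n\subset\XX(F)$ be the union of these sets. If $b$ comes from an embedding $K\to F$, then $\XX_b(F)_n$ is the set $X(F)_n$ of the introduction. The sets $\Sigma_n$ decrease with $n$. Every $x\in X(K)$ extends to a section of $\pi$, since $B$ is smooth and the fibers contain no rational curves, and so $x(b)\in\XX_b(F)_n$. We have imposed no local conditions on $\Sel_n$. Conditions satisfied by the rational points can only shrink the locus, so our results hold for any choice of them, and for any choice of the model $B$.

A \emph{test variety} is a smooth geometrically connected $F$-variety $Y$ with $Y(F)\neq\emptyset$, together with a morphism $Y\to\XX_F$ whose composition with $\pi$ is dominant. We pull all local systems back to $Y$ and write $\Yb=Y_{\bar F}$. The image of $\pi_1(\Yb)$ has finite index in $\pi_1(B_{\bar k})$. Hence the Zariski closures of $\pi_1(\Yb)$ and $\pi_1(Y)$ acting on $V$ are $\Sp(V)$ and $\GSp(V)$.

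Let $\UU=\operatorname{Aut}(P)$ be the unipotent fundamental group based at the variable point, and let $\fu$ be its Lie algebra. Then $Q_a=\operatorname{Isom}(P_a,P)$ is a left $\UU$-torsor. A point $y\in Y(F)$ maps into $\Sigma_n$ exactly when some $Q_{a,y}$ has a point fixed by $G_F$. We call $Y$ \emph{degenerate} if, in depth $3$, there is an $a\in\Sel_3$ for which $Q_a$ has a point fixed by $\pi_1(\Yb)$.

For the rest of the section we fix $n\ge5$, a test variety $Y$, and a point $y_0\in Y(F)$.

Call a local system on $Y$ \emph{pure of weight $w$} if it comes from an algebraic representation of $\GSp(V)$ on which a scalar $t$ acts by $t^{-w}$. Call it \emph{mixed} if it has an increasing filtration $W$ with $\gr_w$ pure of weight $w$. Pure systems of different weights have no common constituent, so every morphism of mixed systems is strictly compatible with $W$. Let
\[
\fp=\bigoplus_{j\ge1}\fp_j
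\]
be the quotient of the free Lie algebra on $V$ by the ideal generated by the symplectic class $\theta\in\Lambda^2V$. By \cite{Lab70}, $\fu$ is mixed, $W$ is its lower central series, and $\gr_{-j}\fu=\fp_j$ for $1\le j\le n$.

Let $A$ be the enveloping algebra of $\fu$ modulo the $(n+1)$st power of its augmentation ideal, and let $E_a=A\times^{\UU}Q_a$. These are mixed local systems with $\gr E_a=\gr A$. They contain $\UU$ and $Q_a$, respectively, as closed subvarieties. Let $\mathcal A\subset\Sel_n$ be the set of $a$ such that $Q_{a,y}$ has a $G_F$-fixed point for at least one $y\in Y(F)$.

\begin{lemma}\label{bigsystem}
There is a finite set $T\subset\mathcal A$ with the following property. Put $\MM=A\oplus\bigoplus_{a\in T}E_a$, and let $\GG$ be the Zariski closure of $\pi_1(\Yb)$ acting on $\MM$. Then, for every $a\in\mathcal A$, the action of $\pi_1(\Yb)$ on $E_a$ factors through an algebraic representation of $\GG$.
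\end{lemma}

\begin{proof}
For any finite $T$, the group $\GG_T$ so defined is an extension of $\Sp(V)$ by a unipotent group of class at most $n$. Let $\fn_T$ be the Lie algebra of the latter. For a representation $R$ of $\Sp(V)$, Zariski density gives
\begin{equation}\label{honeinj}
\Hom_{\Sp}(\fn_T^{\mathrm{ab}},R)=H^1(\GG_T,R)\hookrightarrow H^1(\Yb,R).
\end{equation}
The constituents of $\fn_T^{\mathrm{ab}}$ occur in $\End(\gr A)$, and \eqref{honeinj} bounds their multiplicities. So $\dim\GG_T$ is bounded independently of $T$. Choose $T$ for which it is maximal. Then $\GG_{T\cup\{a\}}\to\GG_T$ is surjective with finite unipotent kernel, and is therefore an isomorphism.
\end{proof}

We fix such a $T$. The Lie algebra of $\GG$ defines a mixed local system $\fg\subset\End(\MM)$, which acts on $\fu$ by derivations. We have $\fg=W_0\fg$ and $\gr_0\fg=\fsp(V)$, and we put $\fn=W_{-1}\fg$.

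We use three results from relative $p$-adic Hodge theory.
\begin{enumerate}
\item[(H1)] A $\Qp$-local system on $Y$ whose stalk at one closed point is de Rham is a de Rham local system \cite{LZ17}.
\item[(H2)] There is a tensor functor $D$ from de Rham local systems on $Y$ to filtered algebraic vector bundles with regular flat connection. It induces Fontaine's functor $D_{\mathrm{dR}}$ at closed points, and it sends $V^\vee$ to the Gauss--Manin connection. Moreover, $\dim_{\Qp}H^0(\Yb,E)=\dim_FH^0_{\mathrm{dR}}(Y,D(E))$ \cite[Theorem~1.1]{DLLZ23}.
\item[(H3)] A de Rham local system $E$ is potentially horizontal semistable near $y_0$ \cite{Shi22} (compare \cite{BS25}). Thus, for $y\in Y(F)$ close to $y_0$, parallel transport $D(E)_{y_0}\to D(E)_y$ comes from an isomorphism of $(\varphi,N,G_F)$-modules. In particular, it identifies $\Dcr(E_{y_0})^{\varphi=1}$ with $\Dcr(E_y)^{\varphi=1}$.
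\end{enumerate}
The stalks of $A$ are de Rham \cite{DN18}. If $a\in\mathcal A$, then $E_a$ and $A$ have isomorphic stalks at some $F$-point. So $\MM$ is de Rham by (H1), and so are all subquotients of tensor constructions on it. For such an $E$ we write $\omega(E)=D(E)_{y_0}$. Let $G\subset\mathrm{GL}(\omega(\MM))$ be the differential Galois group of $D(\MM)$.

\begin{lemma}\label{diffgal}
The group $G$ is an extension of $\Sp(\omega(V))$ by a unipotent group, and its Lie algebra is $\omega(\fg)$.
\end{lemma}

\begin{proof}
The group $G$ preserves $W$ and acts on $\gr\omega(\MM)$ through its action on $\omega(V)$. The Gauss--Manin connection is regular and has big monodromy, so the image of $G$ on $\omega(V)$ is the symplectic group. This proves the first claim.

In particular, neither $G$ nor $\GG$ has a non-trivial character. By Chevalley's theorem, each is the subgroup of the general linear group that fixes its own invariants in all tensor constructions. Let $E$ be a tensor construction on $\MM$, and let $E^0$ be its $\GG$-invariant part. The system $E^0$ is pulled back from $F$, so $D(E^0)$ is a trivial connection. The equality of dimensions in (H2) gives $\omega(E)^G=\omega(E^0)$. Hence the comparison isomorphism $\MM_{y_0}\otimes B_{\mathrm{dR}}\cong\omega(\MM)\otimes B_{\mathrm{dR}}$ identifies $\GG$ with $G$. It also identifies $\fg_{y_0}$ with $\omega(\fg)$.
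\end{proof}

Let $\PP\to Y$ be the principal $G$-bundle with flat connection attached to $D(\MM)$. A point $\psi\in\PP$ above $y$ gives isomorphisms $\omega(E)\to D(E)_y$, compatible with tensor products and with morphisms of local systems. Parallel transport defines an analytic horizontal section $s$ of $\PP$ near $y_0$.

\begin{lemma}\label{negative}
If $E$ is mixed with negative weights and $y\in Y(F)$, then $\Dcr(E_y)^{\varphi=1}=0$. In particular, $E_y^{G_F}=0$.
\end{lemma}

\begin{proof}
By left exactness we may assume that $E$ is irreducible and pure of weight $w<0$. It is then a direct summand of a Tate twist of a tensor power of $V$. The weight--monodromy theorem holds for abelian varieties (see \cite{CI99} for the $p$-adic realization), and it passes to tensor products and summands. So Frobenius has weights at most $w$ on the kernel of $N$ in $D_{\mathrm{pst}}(E_y)$.
\end{proof}

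A linear map $c:\fg\to\fu$, in any realization, is a \emph{cocycle} if
\begin{equation}\label{cocycle}
c([\xi,\eta])=\xi\cdot c(\eta)-\eta\cdot c(\xi)+[c(\xi),c(\eta)].
\end{equation}
If $c$ preserves $W$, it induces a graded cocycle $\bar c$, with components $\bar c_j:\gr_{-j}\fg\to\fp_j$. The map $\bar c$ vanishes on $\gr_0\fg=\fsp$, so by \eqref{cocycle} it is $\fsp$-equivariant.

Put $H=W_0\Hom(\fg,\fu)$ and
\[
\Lambda=\Dcr(H_{y_0})^{\varphi=1}\otimes_{\Qp}F\subset\omega(H).
\]
By Lemma~\ref{negative}, the linear map $c\mapsto\bar c$ is injective on $\Lambda$. Let $\CC$ be the locally closed subvariety of the affine space $\Lambda$ consisting of the cocycles with $(\bar c_1,\bar c_2,\bar c_3)\neq0$.

\begin{theorem}\label{cocyclethm}
Suppose that $Y$ is not degenerate. If $y\in Y(F)$ is close enough to $y_0$ and maps into $\Sigma_n$, then there is a $c\in\CC(F)$ with
\[
s(y)(c)\in\Fil^0D(H)_y.
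\]
\end{theorem}

\begin{proof}
Choose $a\in\Sel_n$ and a $G_F$-fixed point $q\in Q_{a,y}$. Then $a\in\mathcal A$, so by Lemma~\ref{bigsystem} the group $\GG$, based at $y$, acts compatibly on $\UU_y$ and $Q_{a,y}$. Define $u:\GG\to\UU_y$ by $h\cdot q=u(h)^{-1}q$. Then $u(hh')=u(h)\,h(u(h'))$, so the differential $c':\fg_y\to\fu_y$ of $u$ satisfies \eqref{cocycle}. It is $G_F$-equivariant because $q$ is fixed.

The action $\fg\otimes E_a\to E_a$ is a morphism of mixed local systems, so it preserves $W$. Since $\xi\cdot q=-c'(\xi)q$, the map $c'$ preserves $W$ too. Thus
\[
c'\in H_y^{G_F}\subset\Dcr(H_y)^{\varphi=1}\cap\Fil^0D(H)_y.
\]
Suppose that $\bar c'_1,\bar c'_2,\bar c'_3$ all vanish. Then $c'$ modulo $W_{-4}\fu$ is a Galois invariant element of $W_{-1}\Hom(\fg,\fu/W_{-4}\fu)_y$, and it is zero by Lemma~\ref{negative}. As $\GG$ is connected, it then fixes the image of $q$ in depth three. This is impossible, since $Y$ is not degenerate. By (H3), the element $c=s(y)^{-1}(c')$ lies in $\Lambda$, and hence in $\CC(F)$.
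\end{proof}

\section{Application to rational points}\label{sec:rational}

We keep the notation of Section~\ref{sec:local}. The following is our main result.

\begin{theorem}\label{mainthm}
Let $\Omega\subset B(F)$ be compact. There are an integer $n$ and a proper Zariski closed subset $B'\subset B_F$ such that
\[
\XX_b(F)_n=\{x(b):x\in X(K)\}\qquad\text{for all }b\in\Omega\smallsetminus B'(F).
\]
\end{theorem}

\begin{proof}
We may assume that $\Omega\ne\emptyset$. The test variety $\XX_F$ is not degenerate. Indeed, the geometric fundamental group of a fiber acts trivially on $P_a$, and already in depth one it acts on $P$ by non-zero translations. By Proposition~\ref{nondense} below, there is an $n$ such that the part of $\Sigma_n$ above $\Omega$ lies in a proper closed subset of $\XX_F$.

Let $Z$ be an irreducible component of this subset. If $Z$ does not dominate $B_F$, we add its image to $B'$. Otherwise $Z$ is generically finite over $B_F$. Choose a resolution of singularities $Y\to Z$, and add to $B'$ the image of the locus over which it is not an isomorphism. If $Y(F)$ is empty, there is nothing more to do. If not, $Y$ is a test variety, and the preimage of $\Omega$ in $Y(F)$ is compact.

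If $Y$ is degenerate, then $Z$ is the section defined by a point of $X(K)$, by Proposition~\ref{rational}. If $Y$ is not degenerate, we apply Proposition~\ref{nondense} again. After increasing $n$, the points of $Y(F)$ above $\Omega$ that map into $\Sigma_n$ lie in a closed subset of dimension less than $\dim B$, and we add its image to $B'$.

There are finitely many components $Z$, so $B'$ is a proper closed subset. Every point of $\Sigma_n$ above $\Omega\smallsetminus B'(F)$ lies on a section coming from $X(K)$. The opposite inclusion was noted in Section~\ref{sec:local}.
\end{proof}

Theorem~\ref{introthm} follows, since $B(F)$ is a countable union of compact sets and the $F$-points of a proper closed subset have measure zero.

\begin{proposition}\label{nondense}
Let $Y$ be a test variety that is not degenerate. For all large $n$, the points of any compact subset of $Y(F)$ that map into $\Sigma_n$ are not Zariski dense in $Y$.
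\end{proposition}

\begin{proof}
Fix $y_0\in Y(F)$. Let $\ZZ\subset\PP$ be the Zariski closure of the projection of
\[
\{(c,\psi)\in\CC\times\PP:\ \psi(c)\in\Fil^0\}.
\]
We show in Proposition~\ref{codim} that the fibers of this variety over $\CC\times Y$ have dimension at most $\dim G-\gamma^n$, where $\gamma>g$. We show in Proposition~\ref{dimbound} that $\dim\CC\le C_Yn^2g^n$. Therefore
\[
\dim\ZZ\le\dim G-\gamma^n+C_Yn^2g^n+\dim Y<\dim G
\]
as soon as $n$ exceeds a bound that does not depend on $y_0$. By Theorem~\ref{cocyclethm}, the points near $y_0$ that map into $\Sigma_n$ lie in $s^{-1}(\ZZ)$. Lemma~\ref{axschanuel} and compactness finish the proof.
\end{proof}

\begin{lemma}\label{axschanuel}
Let $\ZZ\subset\PP$ be closed with $\dim\ZZ<\dim G$. Then the germ of $s^{-1}(\ZZ)$ at $y_0$ is contained in a proper Zariski closed subset of $Y$.
\end{lemma}

\begin{proof}
We use \cite[Theorem~A]{BCFN}. It concerns a flat principal $G$-bundle over an irreducible complex variety, whose Galois group is $G$, where $G$ is \emph{sparse}: no proper connected analytic subgroup is Zariski dense. It states that if an irreducible algebraic subvariety $\ZZ$ meets a horizontal leaf in an irreducible analytic set $\mathcal V$ with $\dim\ZZ<\dim\mathcal V+\dim G$, then $\mathcal V$ projects into a subvariety of the base on which the Galois group is smaller. In particular, it projects into a proper subvariety.

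Choose an embedding $F\subset\C$. The group $G_\C$ is sparse. Indeed, the Lie algebra of a Zariski dense analytic subgroup contains the derived algebra of $\operatorname{Lie}G_\C$. By Lemma~\ref{diffgal} the abelianization of $G_\C$ is a vector group, and all connected analytic subgroups of a vector group are algebraic.

To pass between $F$ and $\C$ we argue as in \cite[\S9]{LV20}. Shrink $Y$ to an affine neighborhood of $y_0$. Let $I$ be the ideal generated by the pullbacks under $s$ of the equations of $\ZZ$, in the ring of convergent power series at $y_0$, and let $\mathfrak m$ be the maximal ideal. The Taylor series of $s$ solves an algebraic linear differential system, so it also converges over $\C$. The zero set of $I_\C$ is a complex germ with finitely many components, each of which lies in a proper subvariety by the theorem just quoted. By the analytic Nullstellensatz, $I_\C$ contains a non-zero regular function on $Y_\C$.

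This function lies in $R\otimes\C$ for some finite-dimensional $F$-subspace $R\subset\mathcal O(Y)$. The spaces $R\cap(I+\mathfrak m^N)$ are defined by finitely many linear conditions, which commute with extension of scalars, so they are all non-zero. They decrease with $N$, and by Krull's theorem their intersection is $R\cap I$. Hence $R\cap I\neq0$.
\end{proof}

\begin{remark}\label{numberfields}
Theorem~\ref{mainthm} applies to points $b\in B(k)$ too. For these it describes the locus cut out by the Selmer set of the family. The Selmer set of the curve $\XX_b/k$ is in general much larger, and our argument gives no control of it. This is why we do not obtain Kim's conjecture for $\XX_b$.
\end{remark}

\section{Computation of the codimension}\label{sec:codim}

We need two facts about the Lie algebra $\fp$, which we consider over an algebraically closed field of characteristic $0$. We write $[\lambda]$ for the irreducible representation of $\Sp_{2g}$ attached to a partition $\lambda$, with $[\lambda]=0$ if $\lambda$ has more than $g$ rows. The first three graded pieces are irreducible:
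\[
\fp_1=[1],\qquad\fp_2=\Lambda^2V/\theta=[1,1],\qquad\fp_3=S_{2,1}V/[V,\theta]=[2,1].
\]
Let $\Der_r(\fp)$ be the space of derivations of degree $r$. The next lemma is standard (compare \cite{Hai11}).

\begin{lemma}\label{inner}
For $r=1,2,3$, every $\fsp$-equivariant map $\fp_r\to\Der_r(\fp)$ is a scalar multiple of $\ad$.
\end{lemma}

\begin{proof}
Let $\mathbb L$ be the free Lie algebra on $V$, and let $\mathfrak r$ be the ideal generated by $\theta$. An element of $\Der_r(\fp)$ lifts to a derivation of $\mathbb L$ that sends $\theta$ into $\mathfrak r_{r+2}=[V,\mathfrak r_{r+1}]$. After changing the lift by a map $V\to\mathfrak r_{r+1}$, we may assume that it kills $\theta$. So $\Der_r(\fp)$ is a quotient of the kernel of the bracket $V\otimes\mathbb L_{r+1}\to\mathbb L_{r+2}$. For $r=1,2,3$ these kernels are the Schur functors
\[
S_{1,1,1}V=[1,1,1]+[1],\quad S_{2,2}V=[2,2]+[1,1]+[0],\quad S_{3,1,1}V=[3,1,1]+[3]+[2,1].
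\]
The decompositions are Littlewood's branching rule when the partition has at most $g$ rows. For $g=2$, the other two follow from $\Lambda^3V\cong V$ and $S^2V\otimes\Lambda^3V\cong S_{3,1,1}V\oplus V$. In each case $\fp_r$ occurs once. Finally, $\ad\neq0$ on $\fp_r$ because $\fp_{r+1}\neq0$.
\end{proof}

Given a symplectic basis $a_1,b_1,\dots,a_g,b_g$ of $V$, let $R_1\subset\fp_1$ be the span of the basis vectors other than $a_1$. Put $R_2=\fp_2$ and $R_3=\fp_3$. Their dimensions are
\[
e_1=2g-1,\qquad e_2=2g^2-g-1,\qquad e_3=\tfrac83(g^3-g).
\]
Since $g\ge2$, we have $e_r>g^r$ in all three cases. Fix a real number $\gamma$ with
\begin{equation}\label{gamma}
g<\gamma<\min_{r\le3}e_r^{1/r}.
\end{equation}

\begin{lemma}\label{free}
The subalgebra of $\fp$ generated by $R_r$ is the free Lie algebra on $R_r$.
\end{lemma}

\begin{proof}
The kernel of the map from $\mathbb L$ to the line spanned by $a_1$ is free on the elements $\ad(a_1)^iz$, where $i\ge0$ and $z$ runs over the other basis vectors. The ideal $\mathfrak r$ is generated, as an ideal of this kernel, by the elements $\ad(a_1)^i\theta$. These relations express $\ad(a_1)^{i+1}b_1$ in terms of the generators with $z\ne b_1$. So the corresponding kernel in $\fp$ is free. It contains $R_r$. By the Shirshov--Witt theorem the subalgebra generated by $R_r$ is free, and its abelianization is $R_r$ for reasons of degree.
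\end{proof}

\begin{proposition}\label{codim}
Suppose that $n$ is large in terms of $g$. For every $c\in\CC(\bar F)$ and $y\in Y(\bar F)$, the subvariety $\{\psi\in\PP_y:\psi(c)\in\Fil^0\}$ has codimension at least $\gamma^n$ in $\PP_y$.
\end{proposition}

\begin{proof}
We work over $\bar F$ and omit $\omega$ from the notation. Let $\psi$ be a point of the subvariety, and use it to pull back the Hodge filtrations from $y$. By Lemma~\ref{diffgal}, the Zariski tangent space at $\psi$ is contained in
\[
\ft=\{\xi\in\fg:\ \xi\cdot c\in\Fil^0\Hom(\fg,\fu)\}.
\]
It suffices to show that $\dim\fg/\ft\ge\gamma^n$. We first find an upper bound for $\bar c(\gr\ft)$, and then a lower bound for $\bar c(\gr\fg)$.

Choose a Lagrangian complement $V'$ to $\Fil^0V$. This gives a decomposition $\fp_j=\bigoplus_i\fp_{j,i}$, where $i$ counts the letters taken from $V'$. Since morphisms of de Rham representations are strict for the Hodge filtration, $\Fil^0\fp_j=\fp_{j,0}$. Let $\bar\eta\in\Fil^0\fsp$ act by $\frac12$ on $\Fil^0V$ and by $-\frac12$ on $V'$. It acts on $\fp_{j,i}$ by $j/2-i$. By strictness again, it lifts to some $\eta\in\Fil^0\fg$.

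Let $\xi\in\ft\cap W_{-j}\fg$, with image $\bar\xi\in\gr_{-j}\fg$. By \eqref{cocycle},
\[
(\xi\cdot c)(\eta)=\xi\cdot c(\eta)-c([\xi,\eta])=\eta\cdot c(\xi)+[c(\eta),c(\xi)].
\]
The left side lies in $\Fil^0\fu$. The right side lies in $W_{-j}\fu$ and has leading term $\bar\eta\cdot\bar c(\bar\xi)$. Hence
\begin{equation}\label{small}
\bar c(\gr_{-j}\ft)\subset\fp_{j,0}\oplus\fp_{j,j/2},
\end{equation}
where the second summand is absent for odd $j$.

Now choose $r\le3$ with $\bar c_r\ne0$. Since $\fp_r$ is irreducible, $\bar c_r$ has an equivariant section $\sigma:\fp_r\to\gr_{-r}\fg$. As $n\ge r+2$, a derivation of degree $r$ of $\gr\fu$ is the same as an element of $\Der_r(\fp)$. By Lemma~\ref{inner}, there is a scalar $\alpha$ such that $\sigma(v)$ acts on $\gr\fu$ as $\alpha\ad(v)$ for all $v\in\fp_r$. Let $\lambda$ be a Lie monomial of length $m\le n/r$, and let $v_1,\dots,v_m\in\fp_r$. Then $\lambda(\sigma v_1,\dots,\sigma v_m)$ acts as $\alpha^m\ad\lambda(v_1,\dots,v_m)$. We claim that
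\begin{equation}\label{words}
\bar c\bigl(\lambda(\sigma v_1,\dots,\sigma v_m)\bigr)=\beta_m\,\lambda(v_1,\dots,v_m),\qquad\beta_m=(\alpha+1)^m-\alpha^m.
\end{equation}
This follows by induction from \eqref{cocycle} and the identity $\beta_{m+m'}=\alpha^m\beta_{m'}+\alpha^{m'}\beta_m+\beta_m\beta_{m'}$.

Since $\beta_1=1$, the set of $m$ with $\beta_m=0$ is either empty or the set of multiples of an integer greater than $1$. Among the four largest integers not exceeding $n/r$, we can therefore find $m<m'$ with $\beta_m\beta_{m'}\neq0$.

Take a symplectic basis adapted to $V=\Fil^0V\oplus V'$. Let $L=\bigoplus L_m$ be the free subalgebra generated by $R_r$, graded by length. It is stable under $\bar\eta$. By \eqref{words}, the image of $\bar c$ contains $L_m\oplus L_{m'}$. Write $L_m=L_m^0\oplus L_m^*$, where $L_m^0$ is the kernel of $\bar\eta$ and $L_m^*$ is the sum of the other eigenspaces. Choose an eigenvector $v\in R_r$ of $\bar\eta$ with non-zero eigenvalue. In a free Lie algebra the centralizer of $v$ is the line through $v$. So, as $m\ge2$, the map $\ad(v)^{m'-m}$ embeds $L_m^0$ into $L_{m'}^*$, and
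\[
\dim L_m^*+\dim L_{m'}^*\ge\dim L_m.
\]
We have $\dim\fp_{j,0}\le g^j$. Comparing with \eqref{small} for $j=rm$ and $j=rm'$, we find that
\[
\dim\fg/\ft\ge\dim L_m-2g^n.
\]
By Witt's formula $\dim L_m\sim e_r^m/m$, and $m\ge n/r-4$. The result now follows from \eqref{gamma}.
\end{proof}

\section{Bounds on the dimension of the space of cocycles}\label{sec:bounds}

The space $H^1(\Yb,\fp_j)$ can be about as large as $\fp_j$ itself. Only a small part of it contributes to $\CC$, and for $j\ge2$ that part is detected at the singular fibers.

\begin{proposition}\label{dimbound}
There is a constant $C_Y$, independent of $n$ and $y_0$, such that $\dim\CC\le C_Yn^2g^n$.
\end{proposition}

\begin{proof}
A point $c\in\CC$ is determined by $\bar c$. By \eqref{cocycle}, $\bar c$ is determined by its restriction to a graded $\fsp$-stable complement of the commutators in $\gr\fn$. By strictness, such a complement is isomorphic to $\gr(\fn^{\mathrm{ab}})$. Multiplicities of representations agree in the \'etale and de Rham realizations, so
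\[
\dim\CC\le\sum_{j=1}^nm_j,\qquad m_j=\dim\Hom_{\Sp}(\gr_{-j}\fn^{\mathrm{ab}},\fp_j).
\]

The morphism $Y\to\XX_F$ is defined over a finitely generated field $k'$ with $k\subset k'\subset F$. The local system $\MM$ is pulled back from $\XX$, so $\MM$ and $\fn$ are defined over $k'$ as well. The injection \eqref{honeinj} for $R=\fp_j$ is then $G_{k'}$-equivariant. The space $\Hom_{\Sp}(\gr_{-j}\fn^{\mathrm{ab}},\fp_j)$ is a subquotient of its source. Both $\Sp$ and the scalars act trivially on this space, and hence so does $G_{k'}$. Thus $m_j$ is at most the multiplicity of the trivial representation as a constituent of $H^1(\Yb,\fp_j)$.

By the Lefschetz theorem and semistable reduction, after a finite extension of $k'$ there is a smooth curve $C\to Y$ with the following two properties. The image of its geometric fundamental group has finite index in $\pi_1(\Yb)$, and the pullback of $\XX\to B$ has semistable reduction on the compactification $\iota:C\to\widehat C$. Then $H^1(\Yb,\fp_j)$ injects into $H^1(C_{\bar k'},\fp_j)$. We may assume that the points of $\widehat C\smallsetminus C$ are rational, and we have an exact sequence
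\[
0\to H^1(\widehat C_{\bar k'},\iota_*\fp_j)\to H^1(C_{\bar k'},\fp_j)\to\bigoplus_{z\in\widehat C\smallsetminus C}(\fp_j)_{I_z}(-1),
\]
where $I_z$ is the inertia group at $z$.

Spread out and consider Frobenius weights. The first term is pure of weight $1-j$ by \cite[Th\'eor\`eme~3.2.3]{Del80}, so it has no trivial constituent when $j\ge2$. Let $t\le g$ be the toric rank of the fiber above $z$. The weights of $V$ at $z$ are $0,-1,-2$, with multiplicities $t$, $2g-2t$, $t$. The part of weight $0$ in $(\fp_j)_{I_z}(-1)$ is a quotient of the twist of the part of weight $-2$ in $V^{\otimes j}$. The latter has dimension
\[
jt^j+\binom j2(2g-2t)^2t^{j-2}\le2j^2g^j.
\]
Hence $m_j\le2j^2g^j\cdot\#(\widehat C\smallsetminus C)$ for $j\ge2$, while $m_1\le\dim H^1(\Yb,V)$. The curve $C$ depends only on $Y$, and summing over $j$ gives the bound.
\end{proof}

\section{Separating points in depth three}\label{sec:separate}

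It remains to identify the degenerate multisections. We use the following theorem of Betts and Dogra \cite{BeDo}. Let $L$ be a finite extension of $\Q_\ell$ with $\ell\ne p$, and consider a smooth projective curve of genus at least $2$ over $L$ with split semistable reduction. If the torsor of $3$-step $\Qp$-unipotent paths between two $L$-points has a $G_L$-fixed point, then the two points reduce to the same irreducible component of the special fiber of the minimal regular model.

\begin{proposition}\label{rational}
Let $Y$ be a degenerate test variety that is generically finite over $B_F$. Then $Y$ maps into the section defined by a point of $X(K)$.
\end{proposition}

\begin{proof}
Let $M$ be an algebraic closure of $\bar F(Y)$, and hence of $\bar F(B)$. The generic point of $Y$ gives a point $x\in X(M)$. By hypothesis, there are a class $a\in\Sel_3$ and an isomorphism $P_a\cong P_x$ of $U_3$-torsors that is equivariant for an open subgroup $\Gamma$ of $\Gal(M/\bar F(B))$.

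Let $\tau$ be an automorphism of $M$ that fixes $K$ and preserves $\bar F$. Since $P_a$ is defined over $K$, applying $\tau$ gives an isomorphism $P_a\cong P_{\tau x}$ that is equivariant for $\tau\Gamma\tau^{-1}$. So the torsor of $3$-step paths from $x$ to $\tau x$ has a point fixed by an open subgroup of $\Gal(M/\bar F(B))$. Lemma~\ref{separate} below, applied over a generically finite cover of $B_{\bar F}$, gives $\tau x=x$. The fixed field of all such $\tau$ is $K$, so $x\in X(K)$.
\end{proof}

\begin{lemma}\label{separate}
Consider a smooth projective family of curves of genus $g\ge2$ with big monodromy, over a smooth connected variety over an algebraically closed field of characteristic $0$. Let $x,x'$ be sections. If the torsor of $3$-step $\Qp$-unipotent paths from $x$ to $x'$ has a point fixed by monodromy, then $x=x'$.
\end{lemma}

\begin{proof}
Suppose that $x\ne x'$. Restrict to a sufficiently general curve in the base and pass to a finite cover. We obtain a family over a curve $C$, still with big monodromy and with $x\neq x'$, whose minimal regular model $\mathcal S\to\widehat C$ is semistable.

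We first show that $x$ and $x'$ meet the same component of every fiber. Descend all the data to a finitely generated field $k_1$, over which the singular fibers and their components, nodes and branches are rational. The representations $\fp_1,\fp_2,\fp_3$ have no invariants, so the fixed path is unique. It is therefore fixed by the arithmetic fundamental group $\pi_1(C_{k_1})$.

Let $z\in\widehat C$ be a point with singular fiber, and let $t$ be a local parameter at $z$. Spread out over a finitely generated $\Z[1/p]$-algebra $R$ with fraction field $k_1$. We can do this so that $t$ is a relative parameter along $z$, the fiber above $z$ has constant dual graph, and its nodes have local equation $uv=t$. Embed $R$ in the ring of integers $\mathcal O_L$ of a finite extension $L$ of some $\Q_\ell$; necessarily $\ell\neq p$. Choose $b\in C(L)$ with the same reduction as $z$ and with $t(b)$ a uniformizer. The pullback of $\mathcal S$ to $\mathcal O_L$ is then the minimal regular model of the fiber above $b$, and its special fiber has the same components as the fiber above $z$. The path from $x(b)$ to $x'(b)$ is fixed by $G_L$. By the theorem of Betts and Dogra, $x$ and $x'$ meet the same component above $z$.

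Next, the existence of a fixed path in depth one means that the Kummer class of $x-x'$ in $H^1(C,V)$ vanishes. Since $V$ has no invariants, the Mordell--Weil group of the Jacobian over the function field of $C$ is finitely generated, by the Lang--N\'eron theorem. So $x-x'$ is torsion, and a multiple of it is linearly equivalent on $\mathcal S$ to a vertical divisor. We have just seen that $x-x'$ is orthogonal to all vertical divisors. Hence
\[
0=(x-x')^2=x^2+x'^2-2\,(x\,.\,x').
\]
But $(x\,.\,x')\ge0$, and sections of a non-isotrivial semistable fibration of genus at least $2$ have negative self-intersection \cite{Ara71}. This is a contradiction.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The general hyperelliptic curve}
Let $B/\Q$ be the space of monic separable polynomials $f$ of degree $2g+1$. The curves $y^2=f(x)$, based at infinity, have big monodromy \cite{ACa79}. Each finite extension of $\Q(B)$ is the function field of a smooth variety $B_1$ that is \'etale over $B$. Theorem~\ref{introthm} applies to $B_1$ for each embedding of its field of constants into $\Qp$. The exceptional subset of $B_1(\Qp)$ has measure zero, and so does its image in $B(\Qp)$. There are countably many finite extensions of $\Q(B)$, and almost every $f$ has algebraically independent coefficients. This proves Corollary~\ref{introcor}.

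\subsection{A family with one parameter}
Let $f\in\Z[x]$ be separable of degree $2g\ge4$, and let
\[
X:\ y^2=f(x)(x-t)
\]
over $K=\Q(t)$, based at infinity. This family has big monodromy \cite[Theorem~10.1.16]{KS99}. Theorem~\ref{mainthm} gives a single $n$ with the following property. For all but finitely many $b\in\Zp$ with $f(b)\in\Zp^\times$, the locus $\XX_b(\Qp)_n$ consists exactly of the specializations of the points of $X(\Q(t))$.

Now embed $K$ in $\Qp$ by sending $t$ to a transcendental $b$. For any $r$, we can find distinct $m_1,\dots,m_r\in\Q$ such that each $f(m_i)(m_i-b)$ is a non-zero square in $\Qp$. Let $K_r\subset\Qp$ be generated over $K$ by the square roots $y_i$ of these elements. The class of $(m_i,y_i)-(\infty)$ is not torsion, because its field of definition ramifies at $t=m_i$, where the Jacobian has good reduction. The group $\Gal(K_r/K)$ acts on these $r$ classes through distinct characters, so the rank over $K_r$ is at least $r$. The Jacobian has Picard number one. For $r\ge g$, therefore, the rank conditions of both \cite{Cha41} and \cite{BD18} fail. Nevertheless, for all $b$ outside a countable set, Theorem~\ref{mainthm} shows that Kim's conjecture holds for $X$ over every one of the fields $K_r$.

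\end{document}
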